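\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\title{Optimal sets, growth and the contact process on amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The contact process has one critical value for global survival and one for local survival. We show that they coincide on every Cayley graph of an amenable group of exponential growth, for instance on lamplighter groups. The proof confines infection paths to isoperimetrically optimal sets, which are hard to cut by an argument of Le Coz \& Gournay. To apply this argument, we show that on any group of exponential growth the supercritical contact process can be compared with a percolation whose edges are independent, symmetric and widely spread.
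\end{abstract}

\section{Introduction}

The contact process was introduced by Harris \cite{Har} as a model for an infection on a graph. An infected vertex recovers at rate $1$ and infects each neighbour at rate $\lambda$. On a Cayley graph, let $\xi_t$ be the infected set at time $t$, starting from the identity $e$ alone. The infection may survive in two senses.

\begin{defn}[Critical values]
\begin{align*}
\lambda_1&=\inf\{\lambda : \PP(\xi_t\neq\varnothing \text{ for all } t)>0\},\\
\lambda_2&=\inf\{\lambda : \PP(e\in\xi_t \text{ for arbitrarily large } t)>0\}.
\end{align*}
\end{defn}

Clearly $\lambda_1\le\lambda_2$. Equality holds on $\Z^d$ by the work of Bezuidenhout \& Grimmett \cite{BG} (see \cite{Li99}). On regular trees of degree at least $3$ there is an intermediate phase, in which the infection survives but leaves every finite set; see Pemantle \cite{Pem}, Liggett \cite{Li96} and Stacey \cite{St}.

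It is a long-standing question whether amenability rules out the intermediate phase on Cayley graphs. For background see Lyons \cite{Ly}, Pemantle \& Stacey \cite{PS} and Swart \cite{Sw}. A positive answer is the analogue of the uniqueness theorem of Burton \& Keane \cite{BK}, whose proof does not apply to oriented paths. Groups which are amenable but grow exponentially are the natural test, because there an infection has as much room to escape as on a tree. To our knowledge the answer was not known for any such group. We settle the question for all of them.

\begin{thm}\label{main}
On every Cayley graph of a finitely generated amenable group of exponential growth, $\lambda_1=\lambda_2$. More precisely, for every $\lambda>\lambda_1$,
\[
\limsup_{t\to\infty}\PP(e\in\xi_t)>0 .
\]
\end{thm}

See \S\ref{sproof} for the proof. An elementary amenable group which is not virtually nilpotent has exponential growth (Chou \cite{Ch}). This gives the following consequence, which covers $\Z_2\wr\Z^d$ and the Baumslag--Solitar groups $BS(1,n)$ with $n\ge2$.

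\begin{cor}
Let $G$ be a finitely generated elementary amenable group, for instance a solvable group, which is not virtually nilpotent. Then $\lambda_1=\lambda_2$ on every Cayley graph of $G$.
\end{cor}

Our method does not treat groups of subexponential growth; see Question \ref{qsub}.

\medskip
Amenability enters through an idea which Le Coz \& Gournay \cite[Lemma 3.2]{LG} used to bound separation profiles. If a set minimises the ratio of boundary to volume, then the pieces of any partition have worse ratios, and the excess has to come from edges between the pieces. Thus an isoperimetric inequality in the group becomes an isoperimetric inequality \emph{inside} the set.

We apply this to a transition kernel for the infection rather than to the Cayley graph. The result is a family of arbitrarily large finite sets in which a confined random walk spreads as fast as in dimension $4$, with uniform constants, until it fills the set. Two such walks rarely meet. A second moment computation then shows that the infection reaches a fixed proportion of the set, and time reversal brings it back to its starting point (Theorem \ref{criterion}).

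The second moment computation needs independence, which the contact process does not offer directly. A second group of results provides it, without any amenability assumption.

\begin{thm}\label{second}
Consider the contact process with $\lambda>\lambda_1$ on a Cayley graph of exponential growth.\\
\textbullet\; For large $t$, $\EE|\xi_t|\ge\exp((\log t)^{2})$.\\
\textbullet\; For every $j\ge1$ there are a time $T$ and a symmetric invariant kernel $k$, with row sums at least $\exp(-Cj^{3/2})$ and entries at most $C\exp(-c2^{j/3})$, such that for all finite sets $A,B$,
\[
\PP(\text{started from $A$, the infection misses $B$ at time $T$})\le\exp\Big(-\sum_{x\in A,\,y\in B}k(x,y)\Big).
\]
\end{thm}

See Propositions \ref{growth} and \ref{layers} for details.

Several auxiliary devices are borrowed. The concave correction in our definition of optimal sets is in the spirit of the sublinear expanders of Koml\'os \& Szemer\'edi \cite{KS}. The second moment method with two independent paths goes back to Cox \& Durrett \cite{CD}; see also \cite{BPP}. Lemma \ref{spread} is the argument of Coulhon \& Saloff-Coste \cite{CS}. Counting the boundary points from which one can escape a finite cluster is the approach of Hermon \& Hutchcroft \cite{HH} to non-amenable percolation. Much stronger tail bounds than Proposition \ref{tail} are now known for unoriented percolation \cite{DERST}; we do not use them. The restarts in \S\ref{sscat} are a classical tool for the contact process \cite{Li99}, and Lemma \ref{junction} is modelled on the proof of Janson's inequality by Boppana \& Spencer \cite{BS}.

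\medskip
{\it Organisation of the paper:} Notation and standard facts are gathered in \S\ref{sdef}. Optimal sets are studied in \S\ref{sopt} and turned into a criterion for local survival in \S\ref{scrit}. The growth of the infection is estimated in \S\ref{sgrow}. In \S\ref{sappl} this estimate is used to check the criterion. Some questions close the paper in \S\ref{sques}.

\section{Definitions}\label{sdef}

Throughout, $G$ is a group with a finite symmetric generating set $\Sigma\not\ni e$ of size $d$. The edges join $x$ to $x\sigma$ for $\sigma\in\Sigma$, and $B(R)$ is the ball of radius $R$ around $e$. We assume exponential growth, so that $|B(R)|\ge e^{\gamma R}$ for some $\gamma>0$ and all integers $R\ge 0$. Let $\nu$ be the uniform measure on $\Sigma\cup\{e\}$.

\begin{defn}[Graphical representation]
On $G\times\R$, place \emph{arrows} along each oriented edge and \emph{cuts} on each vertex, at the times of independent Poisson processes. An \emph{open path} moves forward in time, crosses no cut, and may \emph{jump} along arrows. We write $A\to B$ if an open path leads from $A$ to $B$. The \emph{cluster} of $A$ is the set of points reached from $A$. A path is \emph{off} a set $X$ if it does not meet $X$.
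\end{defn}

The set $\xi_t=\{x:(e,0)\to(x,t)\}$ is, up to a linear time change, the contact process whose parameter is the ratio of the two rates. We use the following standard facts \cite{Li99}.
\begin{itemize}
\item The law is invariant under left translations, time shifts and time reversal.
\item Harris' inequality holds: events which are increasing in the arrows and decreasing in the cuts are positively correlated.
\item Given a cluster $X$, the configuration off $X$ has its original law. The same holds for backward clusters.
\end{itemize}

\begin{defn}[Levels]
Fix $\lambda>\lambda_1$, and write $\lambda=\lambda_0e^{4\delta}$ with $\lambda_0>\lambda_1$ and $\delta>0$. At \emph{level} $s\in[0,2\delta]$, arrows have rate $\lambda_0e^{s}$ and cuts have rate $e^{-s}$. The levels are coupled so that, as $s$ increases, new arrows appear and each cut disappears at rate $1$.
\end{defn}

Level $2\delta$ is the contact process with parameter $\lambda$, and it is the level meant when none is specified. Let $\theta>0$ be the survival probability at level $0$. Let $m_s(t)=\EE|\xi_t|$ at level $s$, and $m=m_{2\delta}$. Constants $c,C,C_0,\dots$ are positive and depend only on the graph, $\lambda$ and $\lambda_0$.

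\begin{lem}\label{basic}
At every level $s$, the following hold.
\begin{enumerate}
\item[(a)] $m_s(t+t')\ge\theta\, m_s(t)$ for $t,t'\ge0$. In particular $m_s\ge\theta$. Also $m_s(t+1)\le Cm_s(t)$.
\item[(b)] Let $I\subset G\times[0,t]$ be a vertical segment of length at most $1$. The expected numbers of $x$ with $(x,0)\to I$ and of $z$ with $I\to(z,t)$ are at most $Cm_s(t)$.
\end{enumerate}
\end{lem}
\begin{proof}
By time reversal, $m_s(t+t')=\EE|AB^{-1}|$, where $A$ and $B$ are independent copies of $\xi_t$ and $\xi_{t'}$. Now $|A|\one_{B\ne\varnothing}\le|AB^{-1}|\le|A||B|$, which gives (a). Once $I$ has been reached, its top is reached with conditional probability at least $1/e$. With (a) this gives the first half of (b), and time reversal gives the second.
\end{proof}

\begin{defn}[Kernels]
A \emph{kernel} is a non-zero finitely supported function $k:G\to[0,\infty)$ with $k(g)=k(g^{-1})$. We write $k(x,y)=k(x^{-1}y)$ and $k(A,B)=\sum_{x\in A,y\in B}k(x,y)$. The \emph{mass} of $k$ is $|k|=\sum_g k(g)$, and $\bar k=k/|k|$. Products are convolutions.
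\end{defn}

The expected number of chains of $n$ arrows starting from $e$ within time $S$ is at most $(d\lambda S)^n/n!$. For an integer $S\ge1$ put $L(S)=\lceil C_0S\rceil$, and define the kernel
\[
K_S(x,y)=\PP\big((x,0)\to(y,S)\text{ with at most $L(S)$ jumps}\big).
\]
We fix $C_0$ so large that $m(S)/2\le|K_S|\le m(S)$ for all $S\ge1$.

\begin{defn}[Layers]
A kernel $k$ is a \emph{layer} of duration $T$ if, for all finite $A,B\subset G$,
\[
\PP\big(A\times\{0\}\not\to B\times\{T\}\big)\le e^{-k(A,B)} .
\]
\end{defn}

Let $\mathcal G_k$ be the random bipartite graph on two copies of $G$ which contains each edge $(x,y)$ independently with probability $1-e^{-k(x,y)}$.

\begin{lem}\label{replace}
Consider a stack of independent time slabs and graphs $\mathcal G_k$, where $k$ is a layer of duration $T$. Replacing a slab of duration $T$ by $\mathcal G_k$ does not increase the probability of connecting two given finite sets at the ends of the stack.
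\end{lem}
\begin{proof}
Condition on the rest of the stack. The connection then occurs if and only if a certain finite set $A$ below the slab is joined to a certain finite set $B$ above it. In $\mathcal G_k$ this fails with probability exactly $e^{-k(A,B)}$.
\end{proof}

\begin{lem}\label{spread}
Let $g_1,\dots,g_n$ be independent with law $\nu$, and let $h_0,\dots,h_n\in G$. The atoms of the law of $h_0g_1h_1\cdots g_nh_n$ are at most $C\exp(-cn^{1/3})$.
\end{lem}
\begin{proof}
Let $f$ be a probability measure on $G$ and $v=\log\|f\|_2^{-2}$. Choose $R\le C(1+v)$ with $|B(R)|\ge4e^v$. The average of $f*\delta_g$ over $g\in B(R)$ has norm at most $\|f\|_2/2$. Hence $\|f-f*\delta_\sigma\|_2\ge\|f\|_2/(2R)$ for some $\sigma\in\Sigma$, and
\[
\|f\|_2^2-\|f*\nu\|_2^2=\tfrac12\sum_{a,b}\nu(a)\nu(b)\|f*\delta_a-f*\delta_b\|_2^2\ge\frac{c\|f\|_2^2}{(1+v)^2}.
\]
So each convolution with $\nu$ increases $(1+v)^3$ by at least a constant, while translations preserve $v$. Finally $\|f\|_\infty\le\|f\|_2$.
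\end{proof}

\section{Lower bound on the return probability from isoperimetry}

In this section $G$ is amenable.

\subsection{Optimal sets and their random walk}\label{sopt}

Let $Q$ be a kernel of mass $1$, and let $M\ge1$ be such that
\begin{equation}\label{heat}
Q^l(g)\le\frac1{2Ml^4}\qquad\text{for all $g\in G$ and $l\ge1$.}
\end{equation}
For a finite set $A$, write $\partial A=Q(A,G\setminus A)$. Put
\[
\psi(v)=\tfrac18\min\big(v,\,M^{1/4}v^{3/4}\big).
\]

\begin{defn}[Optimal sets]
A finite set $F$ is \emph{optimal} if it minimises the corrected ratio
\[
\frac{\partial A-\psi(|A|)}{|A|}
\]
among the non-empty sets $A$ with $|A|\le|F|$.
\end{defn}

\begin{lem}\label{exist}
There are arbitrarily large optimal sets.
\end{lem}
\begin{proof}
Given $A\ne\varnothing$, let $l=\lceil(|A|/M)^{1/4}\rceil$. By \eqref{heat}, $Q^l(A,G\setminus A)\ge|A|/2$. Since $Q^l(A,G\setminus A)\le l\,\partial A$, we get $\partial A\ge2\psi(|A|)$. Thus the corrected ratio is always positive. By amenability its infimum is $0$. It takes finitely many values on sets of size at most $n$, so it has a minimiser among them. This minimiser is optimal, and its size tends to infinity with $n$.
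\end{proof}

This is the only use of amenability in the paper. The next lemma is the argument of \cite[Lemma 3.2]{LG}, applied to the corrected ratio.

\begin{lem}\label{cut}
Let $F$ be optimal with $|F|\ge2M$. If $A\subset F$ and $|A|\le|F|/2$, then
\[
Q(A,F\setminus A)\ge\tfrac18\psi(|A|).
\]
\end{lem}
\begin{proof}
Let $a=|A|$, $n=|F|$, and let $\beta$ be the corrected ratio of $F$. Every $A'\subset F$ satisfies $\partial A'\ge\beta|A'|+\psi(|A'|)$, with equality for $A'=F$. Therefore
\[
2Q(A,F\setminus A)=\partial A+\partial(F\setminus A)-\partial F\ge\psi(a)+\psi(n-a)-\psi(n).
\]
On $[n/2,n]$ the function $\psi$ is a multiple of $v^{3/4}$, and $\psi(v)/v$ is non-increasing everywhere. Hence
\[
\psi(n)-\psi(n-a)\le\tfrac34\,a\,\frac{\psi(n/2)}{n/2}\le\tfrac34\psi(a).\qedhere
\]
\end{proof}

Fix such a set $F$ and put $q(x)=Q(\{x\},F)$. Applying the lemma to singletons gives $1/64\le q(x)\le1$ on $F$. The \emph{confined walk} on $F$ has transition probabilities $P(x,y)=Q(x,y)/q(x)$. It is reversible with respect to $q$.

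\begin{lem}\label{walk}
There is an absolute constant $C$ such that, for $x\in F$ and $1\le l\le(|F|/M)^{1/2}$,
\[
\sum_yP^l(x,y)^2\le\frac C{Ml^2}.
\]
\end{lem}
\begin{proof}
Constants in this proof are absolute, and norms are taken in $\ell^2(F,q)$. Let $f_l=P^l(x,\cdot)/q$. Then $f_{l+1}=Pf_l$ and $\sum qf_l=1$, and $\|f_l\|$ is non-increasing. It suffices to bound $\|f_l\|^2$.

Let $U\subset F$ with $|U|\le|F|/2$. The operator $\one_UP\one_U$ is self-adjoint with non-negative entries, so its norm is its top eigenvalue. By Cheeger's inequality and Lemma \ref{cut}, this norm is at most $1-\frac12\big(\psi(|U|)/(8|U|)\big)^2$.

Let $a\ge256/|F|$. The set $U=\{f_l>a\}\cup\{f_{l+1}>a\}$ has at most $128/a\le|F|/2$ points, and $(f_{l+1}-a)_+\le\one_UP\one_U(f_l-a)_+$. Consequently
\[
\|(f_{l+1}-a)_+\|\le\big(1-c\min(1,\sqrt{Ma})\big)\,\|(f_l-a)_+\|.
\]
Moreover $\|f_l\|^2\le\|(f_l-a)_+\|^2+2a$. So $\|f_l\|^2$ drops from $8a$ to $4a$ within $C(1+(Ma)^{-1/2})$ steps.

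By \eqref{heat}, $\|f_1\|^2\le2^{11}/M$. Apply the previous step successively with $a=2^{8-i}/M$, for $i=0,1,\dots$, as long as $2^i\le|F|/M$. For each such $i$ we obtain $\|f_l\|^2\le2^{10-i}/M$ once $l\ge C2^{i/2}$. The lemma follows.
\end{proof}

\subsection{A criterion for local survival}\label{scrit}

\begin{thm}\label{criterion}
There is an absolute constant $C_*$ with the following property. Let $G$ be amenable, and let $k$ be a layer of mass $\rho\le1$. Let $S\ge1$ be an integer, and put $K=K_S$, $V=|B(2L(S))|$ and $Q=\bar k\bar K\bar k$. Suppose that $M$ satisfies \eqref{heat} and that
\[
|K|\ge2^{20}\rho^{-2},\qquad M\ge C_*V^3\rho^{-4},\qquad \max\bar k\le1/M .
\]
Then
\[
\boxed{\ \limsup_{t\to\infty}\PP(e\in\xi_t)\ge\frac1{4M^2}.\ }
\]
\end{thm}

\begin{proof}
Take a large optimal set $F$ for $Q$, a point $x_0\in F$, and $n=\lfloor(|F|/M)^{1/2}\rfloor$. Let $T$ be the duration of $k$.

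\emph{Step 1: weighted paths.} Stack $n$ independent periods. Each period consists of a copy of $\mathcal G_k$, a slab of duration $S$, and a second copy of $\mathcal G_k$. A \emph{route} is a sequence $(x_0,y_0,z_0,x_1,\dots,x_n)$. It is \emph{open} if, in each period $i$, the edges $(x_i,y_i)$ and $(z_i,x_{i+1})$ are present and $y_i$ is joined to $z_i$ across the slab with at most $L(S)$ jumps. Let $\pi$ be the Markovian law on routes whose transition over one period is
\[
\bar k(x,y)\,\bar K(y,z)\,\bar k(z,x_+)\,\frac{\one_F(x_+)}{q(x)} .
\]
Under $\pi$, the sequence $(x_i)$ is the confined walk. Put
\[
Z_x=\sum_{\omega:\ x_n=x}\pi(\omega)\,\frac{\one\{\omega\text{ is open}\}}{\PP(\omega\text{ is open})},
\]
the sum being over the support of $\pi$. Then $\sum_x\EE Z_x=1$. By Cauchy--Schwarz,
\begin{equation}\label{cs}
\sum_{x\in F}\PP(Z_x>0)\ge\Big(\sum_{x\in F}\EE Z_x^2\Big)^{-1}.
\end{equation}

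\emph{Step 2: two routes over one period.} Take two independent routes with law $\pi$, the second one denoted with primes. In each period, give them as \emph{weight} the probability that both are open there, divided by the product of the two separate probabilities. The weight is a product of three factors.
\begin{itemize}
\item A copy of $\mathcal G_k$ contributes $1$, unless both routes use the same edge $(a,b)$. In that case it contributes at most $2/k(a,b)$.
\item The slab contributes at most $1/K(y,z)$. It contributes $1$ unless $y$ and $y'$ are at distance at most $2L(S)$, an event which we call a \emph{contact}.
\end{itemize}
A shared edge forces a contact, so the weight is $1$ when there is no contact.

Let $\mathcal R$ be the transition operator on pairs $(x,x')\in F^2$, with the weight included. Let $\mathcal I$ be the part of $\mathcal R$ coming from contacts, and let $\mathcal P=P\otimes P$. With $\Delta$ the diagonal of $F^2$,
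\[
\sum_x\EE Z_x^2=\mathcal R^n\one_\Delta(x_0,x_0),\qquad \mathcal R\le\mathcal P+\mathcal I .
\]

Let $\chi(x,x')$ be the probability of a contact when $y,y'$ are independent with laws $\bar k(x,\cdot)$ and $\bar k(x',\cdot)$. The matrix $\chi$ is symmetric, its row sums are at most $V$, and its entries are at most $V/M$.

To bound $\mathcal I$, replace $\one_F(x_+)\one_F(x_+')/(q(x)q(x'))$ by $2^{12}$ and sum over the three parts of the period in turn. The first copy of $\mathcal G_k$ contributes at most $\chi+2\rho^{-1}\one_\Delta$. The slab contributes at most $|B(L(S))|/|K|\le V$. The last copy contributes at most $1+2\rho^{-1}$. Hence
\begin{equation}\label{mass}
\mathcal I\one\le\Gamma(\chi+\one_\Delta),\qquad\text{where }\Gamma=6\cdot2^{12}V\rho^{-2}.
\end{equation}

Now start from $x=x'$ and require $x_+=x_+'$. There are three cases.
\begin{itemize}
\item Identical routes contribute at most $2^{12}\cdot\frac2\rho\cdot\frac1{|K|}\cdot\frac2\rho\le\frac1{64}$.
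\item Routes with $y\ne y'$ contribute at most $\Gamma\chi\le\Gamma V/M$.
\item Routes with $y=y'$ and $z\ne z'$ contribute at most $2^{12}\cdot\frac2\rho\cdot V\cdot\frac1M\le\Gamma/M$.
\end{itemize}
Thus $\mathcal I\one_\Delta\le1/32$ on $\Delta$ if $C_*$ is large.

\emph{Step 3: a test function.} Let $\varphi=\one_\Delta+32\Gamma\chi$. We claim that, if $C_*$ is large, then $\varphi\le2$ and
\begin{equation}\label{test}
\mathcal I\one\le\Gamma\varphi,\qquad \mathcal I\varphi\le\frac\varphi{16},\qquad \mathcal P^l\varphi\le\frac1{16\,\Gamma(l+1)^2}\quad(1\le l\le n).
\end{equation}
Note that $M/(\Gamma^2V)$ is at least an absolute multiple of $C_*$. This gives $\varphi\le2$. The first inequality in \eqref{test} follows from \eqref{mass}.

For the second, $\mathcal I\one_\Delta\le\varphi/32$ holds on $\Delta$ by Step 2 and off $\Delta$ by \eqref{mass}. In addition $32\Gamma\,\mathcal I\chi\le32\Gamma^2(V/M)\varphi\le\varphi/32$.

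For the third, the matrix $\varphi$ has norm at most $1+32\Gamma V$ on $\ell^2(F)$. So Lemma \ref{walk} gives $\mathcal P^l\varphi\le C\Gamma V/(Ml^2)$, with $C$ absolute. This proves the claim.

\emph{Step 4: conclusion.} Decomposing according to the last contact,
\[
\mathcal R^i\le\mathcal P^i+\sum_{a=0}^{i-1}\mathcal R^a\,\mathcal I\,\mathcal P^{i-a-1}.
\]
By \eqref{test}, the numbers $w_i=\mathcal R^i\varphi(x_0,x_0)$ satisfy $w_0\le2$ and
\[
w_i\le\frac1{16(i+1)^2}+\frac1{16}\sum_{a=0}^{i-1}\frac{w_a}{(i-a)^2}\qquad(1\le i\le n).
\]
Since $\sum_{a<i}(i-a)^{-2}(a+1)^{-2}\le14(i+1)^{-2}$, induction gives $w_i\le2(i+1)^{-2}$. In particular $\sum_x\EE Z_x^2\le w_n\le2M/|F|$.

By \eqref{cs}, some $x\in F$ has $\PP(Z_x>0)\ge1/(2M)$. By Lemma \ref{replace}, $\PP((x_0,0)\to(x,t))\ge1/(2M)$ for $t=n(2T+S)$. By time reversal, the independent event $(x,t)\to(x_0,2t)$ has the same probability. Hence $\PP(e\in\xi_{2t})\ge1/(4M^2)$. Lemma \ref{exist} allows $n$ to be arbitrarily large.
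\end{proof}

\section{Lower bounds on the size of the infection}\label{sgrow}

The aim of this section is Proposition \ref{growth}. We first show that a long-lived cluster rarely dies. This lets us move an infection to a very unpredictable position, which in turn forces the infection to grow.

\subsection{Exits}

A \emph{cell} is a segment $\{x\}\times[n,n+1)$ with $n\in\Z$. Let $\|X\|$ be the number of cells which meet $X$.

Almost surely, a cluster which dies out is a finite union of vertical intervals $\{x\}\times[a,b)$ whose \emph{top ends} $(x,b)$ are cuts, at distinct non-integer times. The same holds for a cluster truncated to the times $[0,t]$, except that the intervals reaching time $t$ contain their endpoint and have no top end.

\begin{defn}[Exits]
Let $X$ be such a set, and take an independent configuration at level $s$. An \emph{exit} is either a top end of $X$, or the head of an arrow leading from $X$ to its complement. Let $Z$ be a space-time point or $\infty$. An exit is \emph{useful for $Z$} if an open path off $X$ leads from it to $Z$. Let $n_s(X,Z)$ be the expected number of useful exits.
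\end{defn}

An open path which starts in $X$ and ends at $Z\notin X$ leaves $X$ for the last time through a useful exit. We shall use this repeatedly.

Let $X_s$ be the cluster of $(e,0)$ at level $s$, truncated to $[0,t]$ if $Z=(z,t)$. Let $\mathcal F_s$ be generated by the sets $X_r$, $r\le s$. The following is a form of Russo's formula.

\begin{lem}\label{russo}
On the event that $X_s$ does not reach $Z$,
\[
\liminf_{h\downarrow0}\ \frac1h\,\PP(X_{s+h}\text{ reaches }Z\mid\mathcal F_s)\ge n_s(X_s,Z).
\]
\end{lem}
\begin{proof}
Given $\mathcal F_s$, the level $s$ configuration off $X_s$ has its original law. Condition on it as well. This decides which top ends, and which positions for an arrow out of $X_s$, are useful. As the level increases, each cut at a top end disappears at rate $1$. New arrows appear at rate $\frac{d}{ds}\lambda_0e^s=\lambda_0e^s$, which is the intensity of arrows at level $s$. So a useful exit opens at a rate equal to the conditional expectation of the number of useful exits. When one opens, the cluster reaches $Z$. Apply Fatou's lemma.
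\end{proof}

We shall also use that a non-decreasing function $f$ satisfies $f(b)-f(a)\ge\int_a^bf'$.

\subsection{Long-lived clusters}

For $g\in B(R)$, fix a walk of $R$ steps from $e$ to $g$, in which pauses are allowed. The \emph{kick} by $g$ from $(x,t)$ attempts to follow the translate of this walk, one step per unit of time, at level $0$. A step succeeds if its endpoints carry no cut during that unit of time and, unless it is a pause, there is an arrow along it. There is a constant $\kappa>0$ such that the kick succeeds with probability at least $\kappa^R$. Using an independent coin, we make this probability exactly $\kappa^R$ for every $g$. A successful kick joins $(x,t)$ to its \emph{landing point} $(xg,t+R)$ inside $xB(R)$.

\begin{lem}\label{escape}
There is a constant $C_1$ such that for every $\eps>0$ the following holds for all large $r$. If $U,W\subset G\times\R$ satisfy $\|W\|\le r$ and $\|U\|\ge r^{C_1}$, then with probability at least $1-\eps$ some infinite open path at level $0$ starts in $U$ and avoids $W$.
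\end{lem}
\begin{proof}
Choose $J\ge1$ with $e^{-\theta J}\le\eps/4$. Say that $(e,0)$ \emph{survives locally} if it is joined, inside $B(\ell)\times[0,\ell]$, to a point at time $\ell$ or at distance $\ell$ from $e$. This event contains survival. We choose $\ell$ so that the difference has probability at most $\eps/(8J)$.

Let $R'=\lceil\log r\rceil$. By exponential growth there is $R\le C\log r$ with $|B(R)|\ge r^2|B(R')|$. Put $N=\lceil J\kappa^{-R}\rceil$, so that $N\kappa^R\le2J$. We choose greedily $N$ points $(x_i,t_i)\in U$ whose boxes
\[
x_iB(R+\ell)\times[t_i,t_i+R+\ell]
\]
are disjoint from each other and from $W$. Each chosen point, and each cell meeting $W$, rules out at most $(2R+2\ell+3)|B(2R+2\ell)|$ cells. For large $r$ both this number and $N$ are at most $r^C$, with $C$ independent of $\eps$. So the choice is possible for a suitable $C_1$.

From each $(x_i,t_i)$ attempt a kick by an independent uniform element $g_i$ of $B(R)$. The events ``kick $i$ succeeds and its landing point survives locally'' are independent, and each has probability at least $\kappa^R\theta$. So one of them occurs, except with probability $\eps/4$. Except with a further probability $\eps/4$, every locally surviving landing point of a successful kick survives forever.

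From a surviving landing point, define a \emph{skeleton} of surviving points at unit time intervals, each joined to the next. To do so, always use the first admissible increment in a fixed enumeration of $G$. The increments are independent of $g_i$ and of the kick. Hence, given that the kick succeeds, the $n$-th point of the skeleton is at any prescribed vertex with probability at most $1/|B(R)|$.

Suppose that an open path through the skeleton meets a cell $\{z\}\times[l,l+1)$ which meets $W$. Then one of two things happens.
\begin{itemize}
\item One of at most three points of the skeleton, determined by $l$, lies within distance $R'$ of $z$. Summed over all $i$ and all cells, this has probability at most $2J\cdot3r|B(R')|/|B(R)|\le6J/r$.
\item A chain of $R'$ arrows ends at $z$ within the times $[l-1,l+1]$. Summed over all cells, this has probability at most $r(2d\lambda)^{R'}/R'!$.
\end{itemize}
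Both bounds are below $\eps/4$ for large $r$.
\end{proof}

\begin{lem}\label{manyexits}
For every $a>0$, every level $s$ and every cluster $X$ which dies out,
\[
n_s(X,\infty)\ge a\log\log\|X\|,
\]
provided $\|X\|$ exceeds a bound depending on $a$ but not on $s$ or $X$.
\end{lem}
\begin{proof}
Fix $\eps>0$ and a large $r_0$, and let $r_{i+1}=(2r_i)^{C_1+1}$. Let $X^b$ be the part of $X$ after time $b$. As $b$ decreases, $\|X^b\|$ increases by at most one at a top end, and at most doubles at an integer time. So whenever $r_i\le\|X\|$ there is a $b_i$ with $r_i\le\|X^{b_i}\|\le2r_i$.

Let $N_i$ be the number of exits useful for $\infty$ at times in $(b_{i+1},b_i]$. Apply Lemma \ref{escape} with $W=X^{b_i}$, $U=X^{b_{i+1}}\setminus X^{b_i}$ and $r=2r_i$. The path it provides is open at level $s$, and its last exit is counted by $N_i$. Hence $\PP(N_i=0)\le\eps$.

On the other hand $\PP(N_i=0)\ge\exp(-C\,\EE N_i)$. Indeed, the number $N_i'$ of arrow exits counted by $N_i$ is Poisson given the configuration off $X$. By Jensen's inequality, $\PP(N_i'=0)\ge\exp(-\EE N_i')$. Each top end is useful with probability at most $1-c$, since a cut may come before any arrow. Harris' inequality combines these bounds.

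Therefore $\EE N_i\ge c\log(1/\eps)$. For large $\|X\|$ there are at least $c\log\log\|X\|$ indices with $r_{i+1}\le\|X\|$, where $c$ does not depend on $\eps$. Sum over them and take $\eps$ small.
\end{proof}

\begin{prop}\label{tail}
For every $a>0$ and all large $t$,
\[
\PP(X_0\text{ reaches time $t$ and }X_\delta\text{ dies out})\le(\log t)^{-a}.
\]
\end{prop}
\begin{proof}
Let $p(s)$ be the probability that $X_0$ reaches time $t$ and $X_s$ dies out. This is a non-increasing function of $s$, and $\|X_s\|\ge t$ on the event in question. Lemmas \ref{russo} and \ref{manyexits} give $p'(s)\le-(a/\delta)(\log\log t)\,p(s)$ almost everywhere. Integrate over $[0,\delta]$.
\end{proof}

\subsection{Scattering the infection}\label{sscat}

\begin{prop}\label{scatter}
For every large $u$ there are an integer $\tau\le\exp((\log u)^{1/4})$ and a random variable $Y\in G\cup\{\dagger\}$ such that
\begin{itemize}
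\item $Y$ depends only on the configurations during $[0,\tau]$ and on auxiliary randomness;
\item $(e,0)\to(Y,\tau)$ at level $\delta$ whenever $Y\ne\dagger$;
\item $\PP(Y\ne\dagger)\ge\theta/2$, and $\PP(Y=y)\le1/u$ for every $y\in G$.
\end{itemize}
\end{prop}
\begin{proof}
Let $n=\lceil(\log u)^4\rceil$, $t=\lceil\exp((\log u)^{1/5})\rceil$ and $\tau=n(t+1)$. We build sets $A_i$, infected at time $i(t+1)$, starting from $A_0=\{e\}$.

Given $A_i\ne\varnothing$, pick $y$ uniformly in $A_i$ and $g$ with law $\nu$. Attempt the one-step kick by $g$ from $(y,i(t+1))$. Call this \emph{trial} successful if the kick succeeds and the level $0$ cluster of its landing point lives for time $t$. In that case, let $A_{i+1}$ consist of the level $\delta$ descendants of the landing point at time $(i+1)(t+1)$. Otherwise let it consist of the level $\delta$ descendants of $A_i$. Finally, let $Y$ be uniform in $A_n$, and put $Y=\dagger$ if some $A_i$ is empty.

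Suppose that $(e,0)$ survives, and that the landing point of every successful trial survives at level $\delta$. Then no $A_i$ is empty. Proposition \ref{tail} with $a=21$ gives
\[
\PP(Y\ne\dagger)\ge\theta-n(\log t)^{-21}\ge\theta/2 .
\]

Each trial succeeds with the same probability $p\ge\kappa\theta$, whatever the past and the value of $g$. After a success, the rest of the construction, seen from the landing point, is independent of the past and of $g$. So if $N$ trials succeed and $Y\ne\dagger$, then
\[
Y=h_0g_1h_1\cdots g_Nh_N,
\]
where the $g_i$ are the kicks of the successful trials. Given $N$ and the $h_i$, they are independent with law $\nu$. The probability that $Y\ne\dagger$ and $N<pn/2$ is at most $e^{-cn}$. By Lemma \ref{spread}, $\PP(Y=y)\le e^{-cn}+C\exp(-cn^{1/3})\le1/u$.
\end{proof}

\subsection{Growth}

\begin{prop}\label{growth}
For all large $S$, $m(S)\ge\exp((\log S)^3)$.
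\end{prop}
\begin{proof}
Take $u$ large, and $\tau$ as in Proposition \ref{scatter}. Let
\[
c_1=\theta^2/8,\qquad j=\lceil\log u\rceil,\qquad l_*=\lceil3j^2/(c_1\delta)\rceil,\qquad T=l_*\tau .
\]
Then $T\le\exp((\log u)^{3/10})$. We claim that $m(T)\ge\theta u^{1/10}$. The proposition follows by taking $u=\exp((\log S)^{10/3})$ and applying Lemma \ref{basic}(a).

Suppose that the claim fails. Then $m_s(t)\le u^{1/10}$ for all levels $s$ and all $t\le T$. Fix $s\in[\delta,2\delta)$ and $t=l\tau$ with $1\le l\le l_*$. Let $X$ be the level $s$ cluster of $(e,0)$, truncated to $[0,t]$. By Lemma \ref{basic}(b) and translation invariance, $\EE\|X\|\le CTu^{1/10}$. So with probability at least $\theta/2$, the set $X$ reaches time $t$ and $\|X\|\le u^{1/4}$. Fix such an $X$, and work in an independent configuration.

For $0\le i<l$, choose a point of $X$ at time $i\tau$. Run the construction of Proposition \ref{scatter} from it, obtaining $Y_i$ at time $t_i=(i+1)\tau$. Let $D_i$ be the number of $z$ such that $(Y_i,t_i)\to(z,t)$ off $X$ at level $s$, with $D_i=0$ if $Y_i=\dagger$. If $D_i>0$, the path leading to $(Y_i,t_i)$ has a last exit, at a time in $(i\tau,t_i]$. This exit is useful for all the $D_i$ points. Different values of $i$ give different exits, so
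\[
\sum_zn_s(X,(z,t))\ge\sum_{i<l}\EE D_i .
\]

The expected number of descendants of $(Y_i,t_i)$ at time $t$ is at least $\frac\theta2m_s(t-t_i)$. We must subtract those which are reached only through $X$. Consider a cell meeting $X$. Since the atoms of $Y_i$ are at most $1/u$, Lemma \ref{basic}(b) shows that $(Y_i,t_i)$ reaches this cell with probability at most $Cu^{1/10}/u$. From the first time this happens, the rest of the cell has at most $Cu^{1/10}$ descendants at time $t$ on average. The total to subtract is thus at most $Cu^{1/4+1/5-1}\le\theta^2/4$. As $m_s\ge\theta$, we get $\EE D_i\ge\frac\theta4m_s(t-t_i)$.

Summing Lemma \ref{russo} over $z$ now gives, for almost every $s\in[\delta,2\delta]$,
\[
\frac d{ds}m_s(l\tau)\ge c_1\sum_{i<l}m_s(i\tau).
\]
Since $\sum_{i<l}\binom ib=\binom l{b+1}$, induction on $l$ yields
\[
m_{\delta+r}(l\tau)\ge\theta\sum_{b\ge0}\binom lb\frac{(c_1r)^b}{b!}\qquad(0\le r\le\delta).
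\]
The term $b=j$ alone gives $m(T)\ge\theta(c_1\delta l_*/j^2)^j\ge\theta u$. This is a contradiction.
\end{proof}

\section{Applications}\label{sappl}

\subsection{Widely spread layers}

We build long layers by joining two shorter ones through a slab. The next lemma says that, if the two layers are sparse enough, the connections across the slab behave almost independently.

\begin{lem}\label{junction}
There is a constant $C_2\ge1$ with the following property. Let $k$ be a layer of duration $T$ and mass $\rho\le1$, and let $S\ge1$ be an integer with $C_2\,\rho\,S\,m(S)\le1$. Then $\frac18kK_Sk$ is a layer of duration $2T+S$.
\end{lem}
\begin{proof}
Fix finite sets $A$ and $B$. By Lemma \ref{replace}, we may replace the first and last $T$ units of time by copies of $\mathcal G_k$. Let $\Pi$ be the set of neighbours of $A$ in the first copy, and $\Pi'$ the set of neighbours of $B$ in the second. Vertices belong to $\Pi$ and to $\Pi'$ independently, with probabilities $1-e^{-w(x)}$ and $1-e^{-w'(y)}$, where
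\[
w(x)=k(A,\{x\})\le\rho,\qquad w'(y)=k(\{y\},B)\le\rho .
\]
Place $\Pi$ at time $0$ and $\Pi'$ at time $S$. We must show that
\begin{equation}\label{janson}
\PP(\Pi\not\to\Pi')\le\exp\Big(-\frac18\sum_{x,y}w(x)K_S(x,y)w'(y)\Big).
\end{equation}

A deterministic space-time path $\zeta$ across the slab with at most $L(S)$ jumps is covered by $CS$ vertical segments of length at most $1$. By Lemma \ref{basic}(b), for $C_2$ large,
\begin{equation}\label{hit}
\PP(\Pi\to\zeta)\le\tfrac14,\qquad\PP(\zeta\to\Pi')\le\tfrac14 .
\end{equation}

Order the vertices, and fix $x$. Let $X$ be the cluster in the slab of the points of $\Pi$ which precede $x$. Let $D$ be the event that $X$ misses $\Pi'$. We claim that
\begin{equation}\label{marg}
\PP\big((x,0)\to\Pi'\mid D\big)\ge\frac12\sum_y\PP(y\in\Pi')K_S(x,y).
\end{equation}

Given $X$ and $D$, the configuration and the set $\Pi'$ have their original law off $X$. For each $y$, let $\hat X_y$ be the set of points joined off $X$ to a point of $\Pi'$ preceding $y$. Consider the event that $y\in\Pi'$ and $(x,0)\to(y,S)$ off $X\cup\hat X_y$. For different $y$ these events are disjoint, because each one makes $y$ the first point of $\Pi'$ reached from $(x,0)$ off $X$.

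Given $X$, $D$ and $\hat X_y$, the configuration off $X\cup\hat X_y$ again has its original law, so we may take it from an independent copy. With probability $K_S(x,y)$, this copy contains a path $\zeta$ from $(x,0)$ to $(y,S)$ with at most $L(S)$ jumps. Choose one, independently of $X$ and $\hat X_y$. The event $D$ is decreasing, and the event $X\cap\zeta\ne\varnothing$ is increasing. So Harris' inequality and \eqref{hit} give
\[
\PP(X\cap\zeta\ne\varnothing\mid D)\le\tfrac14 .
\]
The bound \eqref{hit} also gives $\PP(\hat X_y\cap\zeta\ne\varnothing\mid X,D)\le\frac14$. This proves \eqref{marg}.

The event $x\in\Pi$ is independent of $D$ and of $\{(x,0)\to\Pi'\}$. Moreover $1-e^{-v}\ge v/2$ for $0\le v\le1$. So adding $x$ to the vertices already examined multiplies the probability of having no connection by at most $1-\frac18w(x)\sum_yK_S(x,y)w'(y)$. Taking the product over $x$ gives \eqref{janson}.
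\end{proof}

\begin{prop}\label{layers}
For every $j\ge0$ there is a layer $k_j$ whose mass $\rho_j$ satisfies
\[
\exp(-C(j+1)^{3/2})\le\rho_j\le1,
\]
and such that $\bar k_j$ is a convolution of probability measures, $2^j$ of which are equal to $\nu$.
\end{prop}
\begin{proof}
Consider the pairs $(x,y)\in A\times B$ with $x=y$ or $x$ adjacent to $y$. A fixed proportion of them can be chosen with disjoint vertex sets. Each of these is joined in unit time with probability at least $c$, by events which are independent. Hence $k_0=\rho_0\nu$ is a layer for every small $\rho_0$.

Given $k_j$, let $S$ be the largest integer with $C_2\rho_jSm(S)\le1$, and put $k_{j+1}=\frac18k_jK_Sk_j$. This is a layer by Lemma \ref{junction}, and $\bar k_{j+1}$ has the required form. We have $\rho_{j+1}\le\rho_j$. So, if $\rho_0$ is small enough, $S$ always exists and lies in the range of Proposition \ref{growth}. Since $m(S)\le1/\rho_j$, that proposition gives
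\[
\log S\le(\log1/\rho_j)^{1/3}.
\]
By maximality of $S$ and Lemma \ref{basic}(a), $\rho_jm(S)\ge c/S$. Therefore $\rho_{j+1}\ge c\rho_j/S$. Thus $v_j=\log(1/\rho_j)$ satisfies $v_{j+1}\le v_j+v_j^{1/3}+C$, which implies $v_j\le C(j+1)^{3/2}$.
\end{proof}

Together with Lemma \ref{spread} and a linear time change, Propositions \ref{growth} and \ref{layers} prove Theorem \ref{second}.

\subsection{Amenable groups of exponential growth}\label{sproof}

\begin{proof}[Proof of Theorem \ref{main}]
We check the hypotheses of Theorem \ref{criterion} for large $j$, with
\[
k=k_j,\qquad M=\exp(2^{j/4}),\qquad S=\lceil\exp(C_3\sqrt j)\rceil .
\]
If $C_3$ is large, Propositions \ref{growth} and \ref{layers} give
\[
|K_S|\ge\tfrac12\exp(C_3^3j^{3/2})\ge2^{20}\rho_j^{-2}.
\]
Next, $V\le(d+1)^{2L(S)}$, so $\log(V^3\rho_j^{-4})\le\exp(C\sqrt j)$. This is negligible compared with $\log M=2^{j/4}$.

Finally, $\bar k$ has $2^j$ factors equal to $\nu$, and $Q^l$ has at least $l2^j$ such factors. By Lemma \ref{spread}, for large $j$ and all $l\ge1$,
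\[
\max\bar k\le C\exp(-c2^{j/3})\le\frac1M,\qquad
\max Q^l\le C\exp\big(-c(l2^j)^{1/3}\big)\le\frac1{2Ml^4}.
\]

Theorem \ref{criterion} now gives $\limsup_t\PP(e\in\xi_t)>0$. The probability that $e$ is infected at arbitrarily large times is at least this $\limsup$. So $\lambda_2\le\lambda$ for every $\lambda>\lambda_1$.
\end{proof}

\section{Questions}\label{sques}

Theorem \ref{criterion} makes no use of growth. Exponential growth is needed in Lemmas \ref{spread} and \ref{escape}, and it is most important in the second, where a kick of polynomially small probability must reach polynomially many vertices.

\begin{ques}\label{qsub}
Does $\lambda_1=\lambda_2$ hold on every Cayley graph of subexponential growth?
\end{ques}

A positive answer would extend Theorem \ref{main} to all amenable groups. For groups growing at least like $\exp(R^\alpha)$, the main missing ingredient is Proposition \ref{tail}.

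Our argument gives returns along a sequence of times, dictated by the sizes of the optimal sets.

\begin{ques}
Under the hypotheses of Theorem \ref{main}, is $\liminf_t\PP(e\in\xi_t)>0$ for every $\lambda>\lambda_1$? Does the complete convergence theorem hold?
\end{ques}

\end{document}
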